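\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,geometry}
\newcommand{\A}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\tr}{\mathrm{tr}}
\theoremstyle{plain}
\newtheorem{definition}{Definition}[section]
\newtheorem{theorem}[definition]{Theorem}
\newtheorem{proposition}[definition]{Proposition}
\newtheorem{corollary}[definition]{Corollary}
\newtheorem{lemma}[definition]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[definition]{Remark}
\numberwithin{equation}{section}

\title{Point-like charges and topological order:\\
Commuting projector Hamiltonians beyond stabilizer codes}
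\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that a three-dimensional commuting projector Hamiltonian with local topological order either has point-like charges or has an invertible ground state. In particular there is no three-dimensional counterpart of the four-dimensional toric code, whose excitations are all loops. The existence of point-like charges was known for translation invariant stabilizer codes, and in theories which take remote detectability as an axiom. We assume no stabilizer structure, translation invariance or mobility, so that non-Abelian and fracton models are not excluded. In $d$ dimensions we show that the ground state is invertible if and only if the excitations at the rim of $k$-dimensional operators, $k\le d/2$, can be created near the rim. A quantitative form of the argument bounds the degeneracy on the three-torus by the cube of an index which counts the charges carried by string operators. Finally, under two assumptions of Haag duality type, a translation invariant model with finitely many point-like sectors has bounded degeneracy and, when degenerate, a string-like logical operator and a bounded energy barrier.
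\end{abstract}

\tableofcontents

\section{Introduction}

Topological order shows itself in two ways: through ground states that no local measurement can distinguish, and through excitations that no local operator can create. The shape of these excitations matters. The two-dimensional toric code has point-like charges, and their diffusion destroys the stored information. The four-dimensional toric code has only loops, and this is why it is a stable memory \cite{DKLP}. In three dimensions the familiar gauge theories have both points and loops, while fracton models have point-like charges which cannot move freely \cite{VHF}. One is led to ask whether a three-dimensional system can be topologically ordered without any point-like charge.

The aim of this paper is to answer this question, in the negative, for commuting projector Hamiltonians with local topological order.

Bravyi and Haah raised the question for stabilizer codes \cite{BH}. Haah showed that degenerate translation invariant stabilizer codes always have a point-like charge, and pointed out that this suggests a general obstruction \cite[Theorem 5]{Ha13}. Shirley, Wickenden, Yang, Beaudry and Hermele have recently shown, in an algebraic framework for Abelian excitations which includes these codes, that line excitations require point excitations \cite{SWY}. These results rest on commutative algebra over Laurent polynomial rings, which is not available for general commuting projectors. On the side of topological field theory, Lan, Kong and Wen argued that a three-dimensional order with only string-like excitations cannot exist \cite{LKW}; see \cite{JF} for the categorical formulation. There the principle of remote detectability is an axiom, and fractons are left out. The entanglement bootstrap \cite{SHM} and the theory of extendible states of Kim, Kitaev and Ranard \cite{KKR} derive topological properties from conditions on the state, but again from conditions which exclude fractons. We assume local topological order for boxes only.

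Our results are three. First, the ground state of a commuting projector Hamiltonian on $\Z^d$ is invertible precisely when the excitations created by open $k$-dimensional operators, $1\le k\le d/2$, are trivial (Theorem \ref{thm:inv}). For $d=3$ only string operators occur, so the absence of point-like charges forces invertibility, and with it the absence of loop excitations. Second, we attach an index $\mu$ to such operators and bound the degeneracy $D_L$ on a torus by it (Theorem \ref{thm:deg}). For $d=3$ the bound reads $D_L\le\mu^3$, with equality for the toric code. Earlier bounds for general codes were in terms of the system size \cite{BPT,Ha21} or of entanglement entropies \cite{Kim}. Third, we pass to superselection sectors of the infinite system. Under two further assumptions, which hold for translation invariant stabilizer codes with topological order, a model with finitely many point-like sectors has bounded degeneracy and, if degenerate, string-like logical operators (Theorem \ref{thm:fin}). This is the analogue for commuting projectors of the no-go theorem of Yoshida \cite{Yo}, see also \cite{Ha13}, with the number of sectors in place of the degeneracy as the hypothesis.

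The main ingredients are the following. We average over all the operators on a handle which create excitations only at its rim. If these excitations are trivial, the average yields a local channel that restores the core of the handle from its lateral collar. Since the ground state is pure, a second channel then grows the core from the rim. So one hypothesis allows us to attach both $k$-handles and $(d-k)$-handles, and half of the values of $k$ suffice to build the whole state. If the excitations are not trivial, the first channel still dominates the identity up to the factor $\mu$, and this limits the size of the logical algebra.

Several of these tools have a history. Covering space by two correctable regions goes back to \cite{BPT}, and handle attachments are used to prove invertibility of topological field theories in \cite{SP}. Growing a state by channels which discard a margin is the basic notion of \cite{KKR}. Entropic invariants for point and line excitations appear in \cite{KB}. Our index is a Pimsner--Popa constant \cite{PP}, in the spirit of the two-interval index of \cite{KLM} and the cone index of \cite{Na}.

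\section{The net of a commuting projector Hamiltonian}
\label{sec:net}

We describe the class of models and collect two elementary lemmas.\smallskip

Let $\Lambda=\Z^d$, $d\ge2$, with the sup metric. Each site carries a Hilbert space of dimension at most $q$. We write $\A(X)$ for the algebra of finitely supported operators with support in $X$, and $X^{+t}$ for the set of sites within distance $t$ of $X$. A \emph{box} is a product of finite intervals, and its \emph{sides} are their cardinalities. We abbreviate ``unital completely positive'' to ucp, and extend maps on $\A(X)$ by the identity on the other sites.

The Hamiltonian is $\sum_p(1-p)$, where the \emph{terms} $p$ are mutually commuting projections. Each term has a support of diameter at most $1$, and a bounded number of terms meet each site. Any finite range is reduced to this case by grouping sites. For finite $X$, let $P(X)$ be the product of the terms supported in $X$. Our standing assumption is the usual one \cite{BHM}.\medskip

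\noindent\emph{Local topological order}: there are an integer $c\ge1$ and a state $\omega$ such that, for every box $B$, we have $P(B^{+c})\neq0$ and
\begin{equation}\label{ltqo}
P(B^{+c})\,a\,P(B^{+c})=\omega(a)\,P(B^{+c})\ ,\qquad a\in\A(B)\ .
\end{equation}

It follows that $\omega$ is the only state giving the value $1$ to all the terms. Hence it is pure. Let $(\cH_0,\Omega)$ be its GNS representation. For finite $X$ we have $\cH_0=\cH_X\otimes\cH'$, and $\A(\Lambda\setminus X)$ acts irreducibly on $\cH'$. A vector, in any representation, is \emph{excited only in $X$} if it is fixed by all the terms disjoint from $X$. A vector of $\cH_0$ fixed by all the terms is a multiple of $\Omega$.

The state $\omega$ is \emph{invertible} if there is a state $\omega'$ of a second spin system on $\Lambda$, with bounded site dimension, such that $\omega\otimes\omega'$ is obtained from a pure product state by a unitary circuit of finite depth with gates of bounded diameter.

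When the family of terms is translation invariant, it defines a Hamiltonian on the torus $\T_L=(\Z/L\Z)^d$ for $L\ge3$. We denote by $\Pi$ the product of all its terms and by $D_L$ the rank of $\Pi$. We put $\cL(X)\doteq\Pi\A(X)\Pi$ and regard it as a space of operators on the range of $\Pi$. A box with sides at most $L$ is identified with its image in $\T_L$.

Let $I$ be a set of terms and $a\in\A(X)$ with $X$ finite. Apply to $a$ the commuting maps $a\mapsto pap+(1-p)a(1-p)$, for all $p\in I$ meeting $X$. We call the result $e_I(a)$ the \emph{pinching} of $a$ by $I$. It commutes with all the terms in $I$, and it is supported in the union of $X$ and the supports of the terms used. If $Q$ is the product of these terms, then
\begin{equation}\label{pinch}
e_I(a)\,Q=QaQ\ .
\end{equation}

\begin{lemma}\label{lem:basic}
The following assertions hold.
\begin{itemize}
\item[(i)] Let $B$ be a box, $a\in\A(B)$ and $a\Omega=0$. Then $aP(B^{+c})=0$. In the translation invariant case $a\Pi=0$, provided that $B^{+c}$ has sides at most $L$.
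\item[(ii)] If the supports of $a$ and $b$ have distance at least $2$, then $\omega(ba)=\omega(b)\omega(a)$. On the torus, under the same condition, $\Pi a\Pi$ and $\Pi b\Pi$ commute.
\end{itemize}
\end{lemma}
\begin{proof}
$(i)$ Apply (\ref{ltqo}) to $a^*a$.

$(ii)$ Let $e(a)$ be the pinching by all the terms, and let $Q$ be as in (\ref{pinch}). The vector $Qa\Omega=e(a)\Omega$ is fixed by all the terms, so it equals $\omega(a)\Omega$. As $Q$ commutes with $b$, we get $\omega(ba)=\omega(bQa)=\omega(b)\omega(a)$. On the torus $Qa\Pi=\Pi a\Pi$, whence $\Pi ba\Pi=\Pi b\Pi a\Pi$. The same holds with $a$ and $b$ exchanged, and $ab=ba$.
\end{proof}

The next lemma is the erasure case of operator algebra error correction \cite{BKK}. We include the short proof.

\begin{lemma}\label{lem:erase}
Let $Q$ be a projection on a finite dimensional space $\cH_1\otimes\cH_2$. Let $\cM$ be a $^*$-algebra of operators which commute with $Q$ and with $Q(a\otimes1)Q$ for all $a\in B(\cH_1)$. Then there is a $^*$-morphism $\theta:\cM\to1\otimes B(\cH_2)$, not necessarily unital, with $\theta(Z)Q=ZQ$ for all $Z\in\cM$.
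\end{lemma}
\begin{proof}
For $a,a'\in B(\cH_1)\otimes1$ and $\xi,\xi'$ in the range of $Q$, the hypothesis gives
\[
\langle a\xi,a'Z\xi'\rangle=\langle aZ^*\xi,a'\xi'\rangle\ .
\]
Therefore $\theta(Z)\,a\xi\doteq aZ\xi$ is well defined on the span of the vectors $a\xi$, and is a $^*$-representation there. Extend it by zero on the orthogonal complement. Then $\theta(Z)$ commutes with $B(\cH_1)\otimes1$.
\end{proof}

\section{Excitations created on handles}
\label{sec:handles}

We now say what it means for the excitations of a given dimension to be trivial, and we measure the failure of triviality by an index. We then construct the two local channels on which the rest of the paper is based.

\subsection{Handles and their index}

A \emph{$k$-handle} is a box $H=H_\parallel\times H_\perp$ with $k$ distinguished \emph{longitudinal} directions, those of $H_\parallel$. Let $H_\perp^\circ$ be obtained from $H_\perp$ by removing the endpoints of each of its intervals. The \emph{core}, the \emph{collar} and the \emph{rim} of $H$ are
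\[
H^\circ\doteq H_\parallel\times H_\perp^\circ\ ,\qquad
N\doteq H\setminus H^\circ\ ,\qquad
C\doteq(H_\parallel^{+1}\setminus H_\parallel)\times H_\perp^{+1}\ .
\]
The rim is empty for $k=0$. It consists of two plates for $k=1$, and is a thickened loop for $k=2$. Define the $^*$-algebra
\[
\cD(H)\doteq\{a\in\A(H)\,:\,a\mbox{ commutes with all the terms disjoint from }C\}\ .
\]
The vectors in $\cD(H)\Omega$ are excited only in $C$. Thus $\cD(H)$ consists of the open string operators for $k=1$, and of the open membrane operators for $k=2$.

Let $E_H(O)\doteq\int U^*OU\,dU$ be the average over the unitary group of $\cD(H)$. It maps $\A(H)$ onto the relative commutant of $\cD(H)$. Taking suitably normalized matrix units of $\cD(H)$, we may write
\begin{equation}\label{kraus}
E_H(O)=\sum_jk_j^*\,O\,k_j\ ,\qquad k_j\in\cD(H)\ .
\end{equation}

\begin{definition}\label{def:index}
For an integer $t\ge1$, the \textbf{index} $\mu_t(H)$ is the least number $\mu$ such that
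\[
\omega(O)\le\mu\,\omega(E_H(O))\qquad\mbox{for all positive }O\in\A(\Lambda\setminus C^{+t})\ .
\]
The handle is \textbf{$t$-trivial} if $\mu_t(H)=1$.
\end{definition}

The index is finite, because $1$ is a linear combination of the $k_j$, and it is at least $1$. A positive functional vanishing on $1$ is zero. So $H$ is $t$-trivial precisely when $\omega\circ E_H=\omega$ on $\A(\Lambda\setminus C^{+t})$. Every $0$-handle is $t$-trivial, since in that case $\cD(H)\Omega=\C\Omega$. For stabilizer codes the index is the number of charge types that $\cD(H)$ can create (Appendix \ref{app}). In general, triviality means that the excitations can be created by acting near the rim.

\begin{lemma}\label{lem:trivial}
If $\cD(H)\Omega\subseteq\A(C^{+t})\Omega$, then $H$ is $(t+1)$-trivial. If $H$ is $t$-trivial, then $\cD(H)\Omega\subseteq\A(C^{+t})\Omega$.
\end{lemma}
\begin{proof}
Let $U\in\cD(H)$ be unitary, with $U\Omega=b\Omega$ and $b\in\A(C^{+t})$. For $O$ supported outside $C^{+(t+1)}$, Lemma \ref{lem:basic}$(ii)$ gives $\omega(U^*OU)=\omega(b^*bO)=\omega(O)$.

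For the second assertion put $R=C^{+t}$ and $\cH_0=\cH_R\otimes\cH'$. The reduced density matrix of $\Omega$ on $\cH'$ is the average of those of the vectors $U\Omega$. If $f$ is its support projection, each $U\Omega$ therefore lies in $\cH_R\otimes f\cH'=\A(R)\Omega$.
\end{proof}

\subsection{Cleaning and growing}

The first channel removes the core of a handle from the support of an observable.

\begin{proposition}\label{prop:clean}
For every handle $H$ there is a ucp map $\Psi_H:\A(H)\to\A(N)$ with the following properties.
\begin{itemize}
\item[(i)] If $H$ is $t$-trivial, then $\omega\circ\Psi_H=\omega$ on $\A(\Lambda\setminus C^{+t})$.
\item[(ii)] In the translation invariant case, let $H^{+(t+c+1)}$ have sides at most $L$. Then the map
\[
O\mapsto\mu_t(H)\,\Pi\Psi_H(O)\Pi-\Pi O\Pi
\]
is completely positive on $\A(\T_L\setminus C^{+t})$.
\end{itemize}
\end{proposition}
\begin{proof}
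Let $I$ be the set of terms disjoint from $C$, and let $Q$ be the product of those which meet $H^\circ$. The latter are supported in $H$. Hence $Q\in\cD(H)$ and, by (\ref{pinch}), $QaQ=e_I(a)Q\in\cD(H)$ for $a\in\A(H^\circ)$. So Lemma \ref{lem:erase} applies to $\cH_{H^\circ}\otimes\cH_N$ and $\cM=E_H(\A(H))$. With $\tr$ the normalized trace, define
\[
\Psi_H(O)\doteq\theta(E_H(O))+\tr(O)\,(1-\theta(1))\ ,\qquad O\in\A(H)\ .
\]
This map is ucp and satisfies
\begin{equation}\label{psiE}
\Psi_H(O)\,Q=E_H(O)\,Q\ .
\end{equation}
By linearity, (\ref{psiE}) holds for operators $O$ with arbitrary support. As $Q\Omega=\Omega$, this proves $(i)$.\smallskip

$(ii)$ Put $\mu=\mu_t(H)$, $R=C^{+t}$ and $\cH_0=\cH_R\otimes\cH'$. With the $k_j$ of (\ref{kraus}), consider the vector $\Xi=\sum_jk_j\Omega\otimes e_j$ in $\cH_0\otimes\C^n$. By the definition of the index, the reduced density matrices on $\cH'$ satisfy $\rho_\Omega\le\mu\,\rho_\Xi$. View $\Omega$ and $\Xi$ as operators $X_\Omega$ and $X_\Xi$ into $\cH'$, defined on the duals of $\cH_R$ and $\cH_R\otimes\C^n$. The inequality reads $X_\Omega X_\Omega^*\le\mu X_\Xi X_\Xi^*$. So $X_\Omega=X_\Xi Y$ for an operator $Y$ with $\|Y\|^2\le\mu$. In other words, there is a row $b=(b_j)$ of elements of $\A(R)$ with
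\[
\sum_jb_jk_j\,\Omega=\Omega\ ,\qquad\|b\|^2\le\mu\ .
\]
Write $k$ for the column $(k_j)$. By Lemma \ref{lem:basic}$(i)$ we have $bk\,\Pi=\Pi$. If $O\ge0$ is supported outside $R$, it commutes with the $b_j$. Using (\ref{psiE}), we get
\[
\Pi O\Pi=\Pi\,k^*O^{1/2}\,b^*b\,O^{1/2}k\,\Pi\le\mu\,\Pi E_H(O)\Pi=\mu\,\Pi\Psi_H(O)\Pi\ .
\]
The same computation applies to positive matrices over $\A(\T_L\setminus R)$.
\end{proof}

The second channel moves the support of an observable from the core to the neighbourhood of the rim. It is obtained from the first one by the uniqueness of purifications.

\begin{proposition}\label{prop:grow}
Let $H$ be $t$-trivial and $R=C^{+t}$. There is a ucp map $\Psi'_H:\A(H\cup R)\to\A(R)$ such that $\omega\circ\Psi'_H=\omega$ on $\A(\Lambda\setminus N)$.
\end{proposition}
\begin{proof}
Let $\tilde H$ be a second copy of the sites of $H$. Take a Stinespring isometry $V:\cH_N\to\cH_{\tilde H}\otimes\cK$ for $\Psi_H$, and put $\Theta=V\Omega$. This vector lives on $H^\circ$, $\tilde H$, $\cK$ and $\Lambda\setminus H$. We write $\tilde H_1$ and $\tilde H_2$ for the copies of $H\cap R$ and $H\setminus R$.

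Identify $\tilde H_2$ with $H\setminus R$. By Proposition \ref{prop:clean}$(i)$, the restriction of $\Theta$ to $\tilde H_2\cup(\Lambda\setminus(H\cup R))$ is the restriction of $\omega$ to $\Lambda\setminus R$. So $\Omega$ and $\Theta$ purify the same state, and $\Theta=V'\Omega$ for an isometry
\[
V':\cH_R\to\cH_{H^\circ}\otimes\cH_{R\setminus H}\otimes\cH_{\tilde H_1}\otimes\cK\ .
\]
For $O\in\A(H^\circ\cup(R\setminus H))$ define $\Psi'_H(O)\doteq V'^*(O\otimes1)V'$. Extend this map to $\A(H\cup R)$ by first taking the normalized partial trace over $N$.

Now let $O\in\A(\Lambda\setminus N)$ act on the factors $H^\circ$ and $\Lambda\setminus H$ of $\Theta$. Since $V$ acts only on $N$, we have $\langle\Theta,O\Theta\rangle=\omega(O)$. Since $\Theta=V'\Omega$, we also have $\langle\Theta,O\Theta\rangle=\omega(\Psi'_H(O))$.
\end{proof}

\section{Invertibility}
\label{sec:inv}

We clean an observable from the lower skeleta of a coarse cubic complex. What is left lies near a lower skeleton of the dual complex, and there we shrink it to a scalar.

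\subsection{Two handle decompositions}
\label{sec:geom}

Fix integers $t\ge1$ and $\ell\ge30dt$. Put $\Delta\doteq3t+3$ and $\delta_j(x)\doteq\mathrm{dist}(x_j,\ell\Z)$. The set
\[
S_k(w)\doteq\{x\,:\,\delta_j(x)>w\mbox{ for at most }k\mbox{ values of }j\}\ ,\qquad S_{-1}(w)\doteq\emptyset\ ,
\]
is a neighbourhood of the $k$-skeleton of the cubic complex with vertices $(\ell\Z)^d$. Everything in this subsection applies to $\T_\ell$ as well as to $\Lambda$.

Let $u\doteq w+2t+3$ and assume $u<\lfloor\ell/2\rfloor$. Consider the sites at which $k$ coordinates have $\delta_j>u$ and the others have $\delta_j\le w+1$. They form a disjoint union of boxes, one for each $k$-cell. We regard these boxes as $k$-handles, with the former coordinates longitudinal, and call this family $\mathfrak{h}_k(w)$. For $H\in\mathfrak{h}_k(w)$ put $R=C^{+t}$. On $H\cup R$ the longitudinal coordinates have $\delta_j\ge w+t+3$, and the others have $\delta_j\le w+t+2$. Hence the \emph{blocks} $H\cup R$ are pairwise disjoint. Counting coordinates, one finds
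\begin{align}
S_k(w)&\subseteq S_{k-1}(u)\cup\textstyle\bigcup_HH^\circ\ ,&H\cap S_{k-1}(u)&=\emptyset\ ,\label{g1}\\
R&\subseteq S_{k-1}(w+\Delta)\ ,&N\cap S_k(w)&=\emptyset\ .\label{g2}
\end{align}
Let $\Psi_{k,w}$ be the product of the maps $\Psi_H$, $H\in\mathfrak{h}_k(w)$. If these handles are $t$-trivial, let $\Psi'_{k,w}$ be the product of the maps $\Psi'_H$. Only finitely many factors act on a given local operator.

\begin{lemma}\label{lem:layer}
The following assertions hold.
\begin{itemize}
\item[(i)] $\Psi_{k,w}$ maps $\A(\Lambda\setminus S_{k-1}(w+\Delta))$ into $\A(\Lambda\setminus S_k(w))$.
\item[(ii)] If the handles are $t$-trivial, $\Psi'_{k,w}$ maps $\A(S_k(w))$ into $\A(S_{k-1}(w+\Delta))$, and both maps preserve $\omega$ on the stated domains.
\end{itemize}
\end{lemma}
\begin{proof}
$(i)$ The image of an operator in the domain avoids the cores. It also avoids $S_{k-1}(u)$, because the operator and the handles do. By (\ref{g1}) it avoids $S_k(w)$.

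$(ii)$ The image is supported in the union of the sets $R$ and of $S_k(w)\setminus\bigcup_HH$. By (\ref{g1}) and (\ref{g2}) this lies in $S_{k-1}(w+\Delta)$.

Finally, apply the factors one at a time. By (\ref{g2}), an operator in the domain of $\Psi_{k,w}$ avoids all the sets $R$, and one in the domain of $\Psi'_{k,w}$ avoids all the collars. As the blocks are disjoint, this remains true for the handles not yet treated. So Propositions \ref{prop:clean}$(i)$ and \ref{prop:grow} apply at each step.
\end{proof}

Now put
\[
m\doteq\lfloor d/2\rfloor\ ,\qquad m'\doteq d-m-1\le m\ ,\qquad w\doteq\lfloor\ell/4\rfloor+1\ .
\]
We use the families $\mathfrak{h}_k(w+(m-k)\Delta)$ for $0\le k\le m$, which we call \emph{primal}. We also use the translates of $\mathfrak{h}_k(w+(m'-k)\Delta)$, $0\le k\le m'$, by the vector $(\lfloor\ell/2\rfloor,\dots,\lfloor\ell/2\rfloor)$, which we call \emph{dual}. A tilde marks translated sets and functions. The condition on $u$ holds for all these families, since
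\begin{equation}\label{size}
w+m\Delta+2t+3\le\ell/4+6dt\le\ell/2-3\ .
\end{equation}
In particular all the handles have sides at most $\ell$. Moreover,
\begin{equation}\label{dual}
\mathrm{dist}\big(\Lambda\setminus S_m(w)\,,\,\Lambda\setminus\tilde S_{m'}(w)\big)\ge2\ .
\end{equation}
Indeed, let $x$ lie in the first set and $y$ in the second. Since $(m+1)+(m'+1)>d$, there is a $j$ with $\delta_j(x)\ge w+1$ and $\tilde\delta_j(y)\ge w+1$. As $\delta_j+\tilde\delta_j\le(\ell+1)/2$, we get $\delta_j(x)-\delta_j(y)\ge2w+2-(\ell+1)/2\ge2$.

\subsection{The criterion}

We can now prove the main result. Translation invariance is not assumed.

\begin{theorem}\label{thm:inv}
For a commuting projector Hamiltonian on $\Z^d$ with local topological order, the following are equivalent.
\begin{itemize}
\item[(i)] The ground state $\omega$ is invertible.
\item[(ii)] For some $t$, every handle is $t$-trivial.
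\item[(iii)] For some $t$, every $k$-handle with $1\le k\le d/2$ and sides at most $30dt$ is $t$-trivial.
\end{itemize}
\end{theorem}
\begin{proof}
$(i)\Rightarrow(ii)$ Write $\omega\otimes\omega'=\omega_0\circ\alpha$. Here $\omega_0$ is a pure product state, and the automorphisms $\alpha$, $\alpha^{-1}$ enlarge supports by at most $r$. Let $\sigma$ be the state of a vector excited only in a finite set $C$. By (\ref{ltqo}), $\sigma$ agrees with $\omega$ on every box $B$ such that $B^{+c}$ is disjoint from $C$. Hence $(\sigma\otimes\omega')\circ\alpha^{-1}$ agrees with $\omega_0$ at each site outside $C^{+(r+c)}$. These marginals are pure, so the two states agree on the whole algebra of those sites. Therefore
\begin{equation}\label{outside}
\sigma=\omega\quad\mbox{on}\quad\A(\Lambda\setminus C^{+(2r+c)})\ .
\end{equation}
Applying this to the vectors $U\Omega$, with $U\in\cD(H)$ unitary, gives $(ii)$ with $t=2r+c$.\smallskip

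$(ii)\Rightarrow(iii)$ is obvious.\smallskip

$(iii)\Rightarrow(i)$ Take $\ell=30dt$. All the primal and dual handles are $t$-trivial. Apply to a local operator $O$ the cleaning maps of the primal families, in the order $k=0,1,\dots,m$. By Lemma \ref{lem:layer} the result is supported outside $S_m(w)$, hence, by (\ref{dual}), inside $\tilde S_{m'}(w)$. Next apply the growing maps of the dual families, in the order $k=m',\dots,1,0$. The result is supported in $\tilde S_{-1}=\emptyset$, so it is a scalar. Each step preserves $\omega$. Thus the composition of the $d+1$ maps is $O\mapsto\omega(O)1$.

Each of these maps is a product of channels on disjoint blocks of bounded diameter. Dilate each channel to a unitary on its block and on an ancilla of bounded dimension, placed at a site of the block. We obtain a circuit of depth $d+1$. It takes a pure product state to a state whose restriction to the original system is $\omega$. Since $\omega$ is pure, this state has the form $\omega\otimes\omega'$.
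\end{proof}

In three dimensions condition $(iii)$ involves only $1$-handles. Together with Lemma \ref{lem:trivial}, this gives the statement announced in the introduction.

\begin{corollary}\label{cor:point}
Let $d=3$ and suppose that $\omega$ is not invertible. For every $t\ge1$ there are a box $H$ with sides at most $90(t+1)$ and a unitary $U\in\A(H)$ with the following properties. The vector $U\Omega$ is excited only in the two plates adjacent to a pair of opposite faces of $H$, and it cannot be obtained from $\Omega$ by any operator supported within distance $t$ of these plates.
\end{corollary}

The four-dimensional toric code shows that the corollary does not extend to $d=4$.

\section{The degeneracy on tori}
\label{sec:deg}

In this section the terms are translation invariant. We show that the degeneracy is limited by the charges that can be carried around the cycles of the torus. For relativistic nets, Brunetti and Ruzzi \cite{BR} bounded the algebra generated by the transporters of a sector along loops in terms of its statistical dimension. Here the bound on such algebras comes from the following inequality of Pimsner--Popa type.

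\begin{lemma}\label{lem:dim}
Let $\Phi$ be a ucp map on $B(\C^D)$ such that $M\Phi-\id$ is completely positive. If a unital $^*$-subalgebra $\cB$ commutes with the range of $\Phi$, then $\dim\cB\le M$.
\end{lemma}
\begin{proof}
Write $\cB\cong\bigoplus_iB(\C^{n_i})$ and $\nu=\dim\cB=\sum_in_i^2$. For large $n$, the space $\C^D\otimes\C^n$ contains a copy $\cK$ of the $\cB$-module $\bigoplus_i\C^{n_i}\otimes\C^{n_i}$. Let $\xi\in\cK$ be the unit vector whose $i$-th component is maximally entangled, with squared norm $n_i^2/\nu$. The average of $|U\xi\rangle\langle U\xi|$ over the unitaries $U\in\cB$ is $\nu^{-1}$ times the projection onto $\cK$.

Let $\sigma$ be the density matrix of the state $O\mapsto\langle\xi,(\Phi\otimes\id)(O)\xi\rangle$. This state does not change when $\xi$ is replaced by $U\xi$. Hence $M\sigma\ge|U\xi\rangle\langle U\xi|$, and so $M\langle U\xi,\sigma U\xi\rangle\ge1$. Averaging over $U$ gives $M/\nu\ge1$.
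\end{proof}

We also recall that every unital $^*$-subalgebra $\cB$ of $B(\C^D)$ satisfies
\begin{equation}\label{cs}
D^2\le\dim\cB\cdot\dim\cB'\ .
\end{equation}
This is the Cauchy--Schwarz inequality for $D=\sum_in_ir_i$, where $r_i$ are the multiplicities.

\begin{theorem}\label{thm:deg}
Let $t\ge c$ and $L\ge30dt$. Let $\mu_k$ be the largest index $\mu_t(H)$ of a $k$-handle with sides at most $L$. Then
\[
D_L^2\le\prod_{k=1}^{\lfloor d/2\rfloor}\mu_k^{\binom dk}\ \prod_{k=1}^{\lceil d/2\rceil-1}\mu_k^{\binom dk}\ .
\]
In particular $D_L\le\mu_1^3$ for $d=3$.
\end{theorem}
\begin{proof}
We may assume $\Pi\ne0$. Use the handles of Section \ref{sec:geom} with $\ell=L$. On $\T_L$ each family of $k$-handles has $\binom dk$ members. By (\ref{size}) and $c\le t$, each $H^{+(t+c+1)}$ has sides at most $L$.

For an operator $O$ on the range of $\Pi$, put $\jmath(O)\doteq O+\tr(O)(1-\Pi)$. This is a ucp map into $\A(\T_L)$. Let $\Psi$ be the composition of the cleaning maps of the primal families, in the order $k=0,\dots,m$, and define
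\[
\Phi(O)\doteq\Pi\,\Psi(\jmath(O))\,\Pi\ .
\]
As in the proof of Lemma \ref{lem:layer}, each handle acts on an operator supported outside its set $C^{+t}$. So Proposition \ref{prop:clean}$(ii)$ applies to one handle after the other. It shows that $M\Phi-\id$ is completely positive, where $M$ is the first product in the statement. By Lemma \ref{lem:layer}$(i)$, the range of $\Phi$ lies in $\cL(\T_L\setminus S_m(w))$.

The cleaning maps of the dual families give, in the same way, a map $\tilde\Phi$. Its constant $\tilde M$ is the second product, and its range lies in $\cL(\T_L\setminus\tilde S_{m'}(w))$. The two ranges commute, by (\ref{dual}) and Lemma \ref{lem:basic}$(ii)$.

Let $\cB$ be the algebra generated by the range of $\tilde\Phi$. Lemma \ref{lem:dim} gives $\dim\cB\le M$ and $\dim\cB'\le\tilde M$. The assertion follows from (\ref{cs}).
\end{proof}

\begin{remark}
If $\omega$ is invertible, Theorems \ref{thm:inv} and \ref{thm:deg} give $D_L\le1$ for all large $L$. So Corollary \ref{cor:point} applies to every model which is degenerate on arbitrarily large three-tori. For the three-dimensional toric code $\mu_1=2$ and $D_L=8$ (Appendix \ref{app}), so the exponent $3$ is optimal. Whenever $D_L$ grows exponentially with $L$, as in the X-cube model \cite{VHF}, so does $\mu_1$.
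\end{remark}

\section{Point-like sectors}
\label{sec:sectors}

So far charges have been defined at a finite scale. We now compare them with the superselection sectors of the infinite system. Throughout this section $d=3$ and the terms are translation invariant.

\subsection{Transport of charges}

A \emph{point-like sector} is an equivalence class of irreducible representations which contain a non-zero vector excited only in a finite set. The class of the GNS representation of $\omega$ is the \emph{vacuum sector}. In this section, and only here, we require two more properties, for every box $B$. Enlarging $c$ if necessary, we use the same constant as in (\ref{ltqo}).\medskip

\noindent\emph{Haag duality}: if $\xi\ne0$ and $\eta$ are vectors of the same irreducible representation, both excited only in $B$, then $\eta\in\A(B^{+c})\xi$.\medskip

\noindent\emph{Extension property}: if $a\in\A(B^{+t})$ annihilates all the vectors excited only in $B$, in all irreducible representations, then $aP(B^{+(t+c)}\setminus B)=0$.\medskip

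The first says that states in the same sector differ only near their excitations. The second says that a charge seen from a shell around $B$ is also seen in the infinite system. They play the part of the stability condition on logical algebras in \cite{Ha16}. Both hold for translation invariant stabilizer codes with topological order, including the fracton codes (Appendix \ref{app}).

Suppose that there are finitely many point-like sectors. Choose a cube $b$, of side $s$, such that each sector has a non-zero vector excited only in $b$. Translations permute the sectors, so every cube of side $s$ has this property. We call these cubes \emph{small}. If the vacuum is the only sector, the empty set has this property too, and we call it small as well.

\begin{lemma}\label{lem:transport}
Let $B_-$, $B_+$ be boxes at distance greater than $2c+1$, and let $b_\pm\subseteq B_\pm$ be small. Let $T$ be the least box containing $b_-\cup b_+$. Then every vector of $\cH_0$ excited only in $B_-\cup B_+$ is a finite sum of vectors $yz\Omega$, where
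\[
y\in\A\big((B_-\cup B_+)^{+(c+1)}\big)\ ,\qquad z\in\A(T^{+(c+1)})\ ,
\]
and $z$ commutes with all the terms disjoint from $b_-\cup b_+$. If $b_\pm=\emptyset$, then $z$ is a scalar.
\end{lemma}
\begin{proof}
Consider first a single box $B$ with a small subset $b$. Let $\cB$ be the algebra of the elements of $\A(B^{+(c+1)})$ which commute with the terms disjoint from $B$. Let $Q\in\cB$ be the product of the terms which meet $B$ but not $b$. Let $f=\sum_iy_iQy_i'$, with $y_i,y_i'\in\cB$, be the unit of the two-sided ideal generated by $Q$. It is a central projection.

In an irreducible representation, let $\cK$ be the space of vectors excited only in $B$, and suppose $\cK\neq0$. By Haag duality and pinching, $\cB$ acts irreducibly on $\cK$. The space $Q\cK$ consists of the vectors excited only in $b$, so it is not zero. Hence $f=1$ on $\cK$. The extension property now gives
\begin{equation}\label{unit}
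(1-f)\,P(B^{+(2c+1)}\setminus B)=0\ .
\end{equation}

Let $\xi\in\cH_0$ be excited only in $B_-\cup B_+$. By (\ref{unit}) for $B_-$, we have $\xi=\sum_iy_i(Qy_i'\xi)$, and each vector $Qy_i'\xi$ is excited only in $b_-\cup B_+$. Repeating the argument for $B_+$, we write $\xi$ as a sum of vectors $y\eta$, with $y$ as in the statement and $\eta$ excited only in $b_-\cup b_+$. If this set is empty, $\eta$ is a multiple of $\Omega$. Otherwise Haag duality for $T$ gives $\eta=z_0\Omega$ with $z_0\in\A(T^{+c})$. Take for $z$ the pinching of $z_0$ by the terms disjoint from $b_-\cup b_+$.
\end{proof}

\subsection{Finitely many sectors}

On $\T_L$ we use the notation of Section \ref{sec:geom} with $\ell=L$. Thus $S_1(w_0)$ is the union of three tubes of width $2w_0+1$ around the coordinate axes.

\begin{theorem}\label{thm:fin}
Assume Haag duality and the extension property.
\begin{itemize}
\item[(i)] The state $\omega$ is invertible if and only if the vacuum is the only point-like sector.
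\item[(ii)] If there are finitely many point-like sectors, there are constants $w_0$ and $D_0$ such that, for all large $L$,
\[
D_L\le\dim\cL(S_1(w_0))\le D_0\ .
\]
\end{itemize}
\end{theorem}
\begin{proof}
$(i)$ If $\omega$ is invertible, (\ref{outside}) shows that a vector excited only in a finite set induces $\omega$ outside a finite set. Its state is then normal in the vacuum representation.

Conversely, let the vacuum be the only sector, and let $H$ be a $1$-handle. If the two plates of its rim have distance at most $2c+1$, then $H\subseteq C^{+(c+1)}$. Otherwise apply Lemma \ref{lem:transport} to these plates, with $b_\pm=\emptyset$. In both cases $\cD(H)\Omega\subseteq\A(C^{+(c+1)})\Omega$. Lemma \ref{lem:trivial} and Theorem \ref{thm:inv} show that $\omega$ is invertible.\smallskip

$(ii)$ We may assume $\Pi\neq0$. Put
\[
w=\lfloor L/4\rfloor+1\ ,\qquad u=w+s+2c+4\ ,\qquad r=s+2c+2\ ,\qquad w_0=r+s+c\ .
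\]
For large $L$, all the relations in $\cH_0$ used below pass to the torus by Lemma \ref{lem:basic}$(i)$. We divide the proof into four steps.\smallskip

\emph{First step: a thick handlebody carries a large algebra.} Let $\cC$ be the algebra of the operators $\Pi W\Pi$, where $W\in\A(S_1(w+1))$ commutes with all the terms. By pinching, $\cL(S_1(w))\subseteq\cC$. So Lemma \ref{lem:erase}, applied to $\Pi$ and $\cC'$, gives $\cC'\subseteq\cL(\T_L\setminus S_1(w))$. By (\ref{dual}), the complement of $S_1(w)$ lies in a translate of $S_1(w)$. Hence $\dim\cC'\le\dim\cC$, and (\ref{cs}) gives $D_L\le\dim\cC$.\smallskip

\emph{Second step: thinning the handles.} Let $K=[-u,u]^3$. For $j=1,2,3$, let $H_j$ be the $1$-handle given by $u<x_j<L-u$ and $|x_i|\le w+1$ for $i\ne j$. These four sets are disjoint and cover $S_1(w+1)$. A term which meets $H_j$ but not its rim is disjoint from $K$ and from the other handles. Therefore an operator $W$ as above lies in
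\[
\A(K)\otimes\cD(H_1)\otimes\cD(H_2)\otimes\cD(H_3)\ .
\]
(This way of cutting a logical operator is used in two dimensions in \cite{HP}.) It is thus enough to study $\Pi va_1a_2a_3\Pi$, with $v\in\A(K)$ and $a_j\in\cD(H_j)$.

Thicken the two plates of the rim of $H_j$ into $K$, to boxes $B_\pm$ of thickness $s$. Let $b_\pm\subseteq B_\pm$ be the small cubes with $0\le x_i<s$ for $i\neq j$. Lemma \ref{lem:transport} gives $a_j\Pi=\sum y_jz_j\Pi$, with $y_j\in\A(K^{+(c+1)})$ and $z_j$ supported in a thin tube. The operators $a_j$, $y_j$, $z_j$ are supported where $\delta_j\ge w+c+4$ and $\delta_i\le w+c+3$ for $i\ne j$. These regions are disjoint for different $j$. Hence
\[
a_1a_2a_3\Pi=\sum y_1y_2y_3\,z_1z_2z_3\Pi\ .
\]

Apply Lemma \ref{lem:transport} again, to $z_j\Omega$. This time $B_-$ and $B_+$ are the rods $r\le x_j\le u$ and $L-u\le x_j\le L-r$, with $0\le x_i<s$ for $i\ne j$, and $b_\pm$ are the small cubes at the ends $x_j=r$ and $x_j=L-r$. All the operators involved are supported where $\delta_j\ge s+c+1$ and $\delta_i\le s+c$ for $i\ne j$. These regions are again disjoint for different $j$.

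We conclude that $\cC$ is contained in the span of operators $\Pi vz\Pi$ of the following kind: $v\in\A(K^{+(c+1)})$, $z\in\A(S_1(s+c))$, and $z$ commutes with all the terms disjoint from the cube $b_0=[-r-s,r+s]^3$.\smallskip

\emph{Third step: shrinking the vertex.} Let $Q$ be the product of the terms which meet $K^{+(c+1)}$ but not $b_0$. The vector $Qv^*\Omega$ is excited only in $b_0$. By Haag duality it equals $v_0\Omega$ for some $v_0\in\A(b_0^{+c})$. So $Qv^*\Pi=v_0\Pi$. Since $Qz\Pi=z\Pi$, we get
\[
\Pi vz\Pi=\Pi vQz\Pi=\Pi v_0^*z\Pi\in\cL(S_1(w_0))\ .
\]
Hence $\cC\subseteq\cL(S_1(w_0))$. With the first step, this proves the first inequality.\smallskip

\emph{Fourth step: the upper bound.} Let $H$ be the $0$-handle with core $[-n,n]^3$, where $n=\lfloor L/2\rfloor-c-4$. The set $G=S_1(w_0+1)\setminus H^\circ$ has a number of sites bounded independently of $L$. The normalized partial trace $\tau_G$ over $G$ is an average of at most $q^{2|G|}$ unitary conjugations, one of which is the identity. With $\jmath$ as in the proof of Theorem \ref{thm:deg}, put
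\[
\Phi(O)\doteq\Pi\,\tau_G\Psi_H(\jmath(O))\,\Pi\ .
\]
By Proposition \ref{prop:clean}$(ii)$ with $t=1$, the map $q^{2|G|}\Phi-\id$ is completely positive. The range of $\Phi$ lies in $\cL(\T_L\setminus S_1(w_0+1))$, so it commutes with $\cL(S_1(w_0))$. Lemma \ref{lem:dim} gives $\dim\cL(S_1(w_0))\le q^{2|G|}$.
\end{proof}

Under these assumptions, then, unbounded degeneracy requires infinitely many point-like sectors. With finitely many, the energy barrier is bounded. We deduce this by a sequential process of the kind used in \cite{LP}.

\begin{corollary}\label{cor:barrier}
In the situation of Theorem \ref{thm:fin}$(ii)$, let $L$ be large and $D_L>1$. There are non-zero vectors $\psi_0,\dots,\psi_n$ such that $\psi_0$ and $\psi_n$ are linearly independent ground states, each $\psi_i$ is obtained from $\psi_{i-1}$ by an operator of bounded diameter, and each $\psi_i$ is fixed by all but a bounded number of terms. The bounds do not depend on $L$.
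\end{corollary}
\begin{proof}
Enumerate the sites of $S_1(w_0)$, starting with the central cube and then moving along each tube in turn. Since $\dim\cL(S_1(w_0))>1$, there is a product $A=A_n\cdots A_1$ of operators on these sites such that $\Pi A\Pi$ is not a scalar. Choose a ground state $\psi_0$ such that $\Pi A\psi_0\notin\C\psi_0$.

Let $Q_i$ be the product of the terms which meet the first $i$ sites but none of the later ones, and put $\psi_i=Q_iA_i\cdots A_1\psi_0$. Since $Q_{i-1}$ commutes with $A_i$, the vector $\psi_i$ is obtained from $\psi_{i-1}$ by applying $A_i$ and some terms meeting the $i$-th site. Moreover $\psi_n=\Pi A\psi_0\ne0$. A term can fail to fix $\psi_i$ only if it meets both one of the first $i$ sites and a later one. The number of such terms is bounded.
\end{proof}

\section{Comments and outlook}

We have shown that, for commuting projector Hamiltonians with local topological order, the excitations below the middle dimension decide whether the ground state is invertible, and that they bound the degeneracy. Remote detectability is nowhere assumed. Its place is taken by Proposition \ref{prop:grow}, which rests on the purity of the ground state.

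Two limitations should be kept in mind. Corollary \ref{cor:point} needs no assumption beyond (\ref{ltqo}), but it gives a non-trivial pair of charges at each scale, and not a single charge which survives at all scales. The passage to a sector of the infinite system, in Theorem \ref{thm:fin}, uses Haag duality and the extension property. We do not know whether these follow from translation invariance and (\ref{ltqo}) outside the stabilizer case. Moreover, the commutativity of the terms is essential to our construction of the algebras $\cD(H)$ and of the cleaning map. We prove nothing about general gapped Hamiltonians.

We close with a question. A self-correcting memory in three dimensions has recently been constructed without translation invariance, and its authors suggest looking for translation invariant examples among non-stabilizer codes \cite{BDL}. By Corollary \ref{cor:barrier}, a model which satisfies our assumptions and has a growing energy barrier on tori must have infinitely many point-like sectors.\smallskip

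\noindent\emph{Can a commuting projector model with infinitely many point-like sectors be self-correcting?}

\appendix
\section{Stabilizer codes}
\label{app}

We check that stabilizer codes satisfy our assumptions, and we compute their index. The sites consist of qubits and the terms are $(1+g)/2$. Here the \emph{generators} $g$ are the translates of finitely many commuting self-adjoint Pauli operators, and they generate a group $\mathcal S$ not containing $-1$. We assume topological order in the form of exactness \cite{Ha13}: every finitely supported Pauli operator commuting with the generators is proportional to an element of $\mathcal S$.

Pauli operators up to phases, formal products of generators, and syndromes form free modules of finite rank over $\mathcal R=\mathbb F_2[\Z^d]$. The map $\sigma$ that evaluates a formal product and the map $\epsilon$ that gives the syndrome of a Pauli operator are homomorphisms. The next lemma is standard commutative algebra; compare \cite{Ha13}.

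\begin{lemma}\label{lem:rees}
For every homomorphism $\phi:\mathcal R^n\to\mathcal R^{n'}$ there is a $c$ such that each element of the image supported in a box $B$ has a preimage supported in $B^{+c}$.
\end{lemma}
\begin{proof}
For $\nu\in\mathbb N^d$, let $F_\nu$ be the space of elements of $\mathcal R^{n'}$ supported in $\prod_j[0,\nu_j]$. Then $\bigoplus_\nu F_\nu$ is a free module of rank $n'$ over $\mathbb F_2[u_1,v_1,\dots,u_d,v_d]$. Here $u_j$ raises $\nu_j$ by one, and $v_j$ does the same and also translates by the $j$-th unit vector. The graded submodule $\bigoplus_\nu(F_\nu\cap\mathrm{im}\,\phi)$ is finitely generated. So an element of the image supported in $B$ is a sum of translates, each supported in $B$, of finitely many fixed elements of the image. Choose preimages of these.
\end{proof}

\begin{proposition}
Such a code has local topological order, Haag duality and the extension property.
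\end{proposition}
\begin{proof}
A Pauli operator in $\A(B)$ either anticommutes with a generator meeting $B$, or is proportional to an element of $\mathcal S$. In the second case, by Lemma \ref{lem:rees} for $\sigma$, this element is a product of generators near $B$. This gives (\ref{ltqo}).

Let $\xi\neq0$ be excited only in $B$, in an irreducible representation. Then $\A(B^{+1})\xi$ contains a joint eigenvector $\xi_0\neq0$ of all the generators, excited only in $B$. The vectors $a\xi_0$, with $a$ a Pauli operator, are joint eigenvectors and span a dense subspace. By exactness, two of them with the same eigenvalues are proportional. So the vectors excited only in $B$ are spanned by those $a\xi_0$ for which $a$ anticommutes only with generators meeting $B$. By Lemma \ref{lem:rees} for $\epsilon$, we may choose $a$ near $B$. This gives Haag duality.

Let $\mathcal S_1$ be generated by the generators disjoint from $B$, and $\mathcal S_2$ by those supported in $B^{+(t+c)}\setminus B$. We claim that, for a suitable $c$, an element of $\mathcal S_1$ supported in $B^{+t}$ lies in $\mathcal S_2$. It has one expression in generators disjoint from $B$ and, by Lemma \ref{lem:rees}, a second one in generators near $B^{+t}$. The two differ by an element of $\ker\sigma$. As $\mathcal R$ is Noetherian, this is a sum of translates of finitely many fixed relations. Add to the second expression those summands which involve a generator meeting $B$. The result involves only generators near $B^{+t}$ and disjoint from $B$, which proves the claim.

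Let $\tau_i$ be the state which is $1$ on $\mathcal S_i$ and vanishes on the Pauli operators not proportional to an element of $\mathcal S_i$. By the claim, $\tau_1=\tau_2$ on $\A(B^{+t})$. The states giving the value $1$ to the terms disjoint from $B$ form a closed face, which contains $\tau_1$ and whose extreme points are pure. So, for $a$ as in the extension property, $\tau_2(a^*a)=\tau_1(a^*a)=0$. Since $\tau_2$ is the trace compressed by $P(B^{+(t+c)}\setminus B)$ and normalized, the extension property follows.
\end{proof}

Finally, let $H$ be a handle. The algebra $\cD(H)$ is spanned by the Pauli operators in it. Let $\mathcal G$ be their group modulo phases, so that $E_H$ is the average over $\mathcal G$. Let $\mathcal G_0$ be the subgroup of those which commute with all the elements of $\mathcal S$ supported outside $C^{+t}$. Outside $C^{+t}$ the state of $a\Omega$ equals $\omega$ if $a\in\mathcal G_0$. Otherwise it is distinguished from $\omega$ with certainty by an element of $\mathcal S$ supported there. Hence
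\[
\mu_t(H)=[\mathcal G:\mathcal G_0]\ .
\]
For a long $1$-handle in the three-dimensional toric code, $\mathcal G/\mathcal G_0$ records the electric charge at one end, which is measured by a closed membrane around that end. So the index is $2$.

\begin{thebibliography}{99}
\bibitem{BDL} S. Balasubramanian, M. Davydova, T.-C. Lin, A passive self-correcting quantum memory in three dimensions, arXiv:2605.10943.
\bibitem{BKK} C. B\'eny, A. Kempf, D. W. Kribs, Generalization of quantum error correction via the Heisenberg picture, Phys. Rev. Lett. 98 (2007) 100502.
\bibitem{BH} S. Bravyi, J. Haah, On the energy landscape of 3D spin Hamiltonians with topological order, Phys. Rev. Lett. 107 (2011) 150504.
\bibitem{BHM} S. Bravyi, M. B. Hastings, S. Michalakis, Topological quantum order: stability under local perturbations, J. Math. Phys. 51 (2010) 093512.
\bibitem{BPT} S. Bravyi, D. Poulin, B. Terhal, Tradeoffs for reliable quantum information storage in 2D systems, Phys. Rev. Lett. 104 (2010) 050503.
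\bibitem{BR} R. Brunetti, G. Ruzzi, Quantum charges and spacetime topology: the emergence of new superselection sectors, Commun. Math. Phys. 287 (2009) 523--563.
\bibitem{DKLP} E. Dennis, A. Kitaev, A. Landahl, J. Preskill, Topological quantum memory, J. Math. Phys. 43 (2002) 4452--4505.
\bibitem{Ha13} J. Haah, Commuting Pauli Hamiltonians as maps between free modules, Commun. Math. Phys. 324 (2013) 351--399.
\bibitem{Ha16} J. Haah, An invariant of topologically ordered states under local unitary transformations, Commun. Math. Phys. 342 (2016) 771--801.
\bibitem{Ha21} J. Haah, A degeneracy bound for homogeneous topological order, SciPost Phys. 10 (2021) 011.
\bibitem{HP} J. Haah, J. Preskill, Logical-operator tradeoff for local quantum codes, Phys. Rev. A 86 (2012) 032308.
\bibitem{JF} T. Johnson-Freyd, On the classification of topological orders, Commun. Math. Phys. 393 (2022) 989--1033.
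\bibitem{KLM} Y. Kawahigashi, R. Longo, M. M\"uger, Multi-interval subfactors and modularity of representations in conformal field theory, Commun. Math. Phys. 219 (2001) 631--669.
\bibitem{Kim} I. H. Kim, Long-range entanglement is necessary for a topological storage of quantum information, Phys. Rev. Lett. 111 (2013) 080503.
\bibitem{KB} I. H. Kim, B. J. Brown, Ground state entanglement constrains low-energy excitations, Phys. Rev. B 92 (2015) 115139.
\bibitem{KKR} I. H. Kim, A. Kitaev, D. Ranard, Topological phases and extendible states, arXiv:2611.39255.
\bibitem{LKW} T. Lan, L. Kong, X.-G. Wen, Classification of (3+1)D bosonic topological orders: the case when pointlike excitations are all bosons, Phys. Rev. X 8 (2018) 021074.
\bibitem{LP} O. Landon-Cardinal, D. Poulin, Local topological order inhibits thermal stability in 2D, Phys. Rev. Lett. 110 (2013) 090502.
\bibitem{Na} P. Naaijkens, Kosaki--Longo index and classification of charges in 2D quantum spin models, J. Math. Phys. 54 (2013) 081901.
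\bibitem{PP} M. Pimsner, S. Popa, Entropy and index for subfactors, Ann. Sci. \'Ecole Norm. Sup. 19 (1986) 57--106.
\bibitem{SP} C. Schommer-Pries, Tori detect invertibility of topological field theories, Geom. Topol. 22 (2018) 2713--2756.
\bibitem{SHM} B. Shi, J.-L. Huang, J. McGreevy, Remote detectability from entanglement bootstrap I: Kirby's torus trick, arXiv:2301.07119.
\bibitem{SWY} W. Shirley, E. Wickenden, B. Yang, A. Beaudry, M. Hermele, Algebraic theory of abelian fractons and beyond, arXiv:2610.40596.
\bibitem{VHF} S. Vijay, J. Haah, L. Fu, Fracton topological order, generalized lattice gauge theory, and duality, Phys. Rev. B 94 (2016) 235157.
\bibitem{Yo} B. Yoshida, Feasibility of self-correcting quantum memory and thermal stability of topological order, Ann. Phys. 326 (2011) 2566--2633.
\end{thebibliography}

\end{document}
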